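\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fe}{\mathfrak{e}}
\DeclareMathOperator{\dv}{div}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Plasma sheath with Coulomb collisions]{Plasma sheath and Bohm criterion for the Vlasov--Poisson--Landau system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
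We construct the plasma sheath for the steady Vlasov--Poisson--Landau system with Coulomb collisions in a half-space bounded by an absorbing wall. The negative wall potential and the collision frequency are arbitrary, and the ratio $\theta$ of ion to electron temperature is small. A sheath exists when the ion speed at infinity satisfies $u^2>1+\frac53\theta$, with a margin which is an arbitrarily high power of $\theta$. Below this threshold, by the same margin, there is no sheath with negligible ion backflow. Thus, however weak the collisions are, the criterion is that of an adiabatic fluid and not the collisionless kinetic one.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The ions of a plasma which fills the half-space $x<0$ are described by the steady Vlasov--Poisson--Landau system
\begin{equation}\label{eq}
v_3\partial_xF-\phi'\partial_{v_3}F=\nu Q(F,F),\qquad \phi''=e^{\phi}-\rho,\qquad \rho=\int_{\R^3}F\,dv.
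\end{equation}
Here $F(x,v)\ge0$ is the ion distribution, $\phi(x)$ is the electric potential, $e^\phi$ is the electron density, and $\nu>0$ measures the strength of the collisions. The units are the Debye length, the cold-ion sound speed and the electron temperature. The Landau operator for the Coulomb interaction is
\begin{equation}\label{Q}
Q(G,F)=\nabla_v\cdot\big(a[G]\nabla_vF-b[G]F\big)=a[G]:\nabla_v^2F+GF,
\end{equation}
where
\[
a[G]=\Phi*G,\quad b[G]=\dv a[G],\quad \Phi(z)=\frac{\Pi(z)}{8\pi|z|},\quad \Pi(z)=\mathbb I-\frac{z\otimes z}{|z|^2},
\]
so that $\dv b[G]=-G$. The wall absorbs the ions and is negatively charged:
\begin{equation}\label{BC}
F(0,v)|_{v_3<0}=0,\qquad \phi(0)=\phi_b<0.
\end{equation}
Put $M_{\rho,u,\theta}=\rho(2\pi\theta)^{-3/2}\exp\{-|v-ue_3|^2/2\theta\}$. Far from the wall the plasma is neutral, and the ions are in equilibrium with drift $u>0$ and temperature $\theta>0$:
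\begin{equation}\label{far}
\lim_{x\to-\infty}\big(\|F(x)-\mu\|_{L^1}+|\phi(x)|\big)=0,\qquad \mu=M_{1,u,\theta}.
\end{equation}
A \emph{solution} on a closed interval $\Omega$ is a distributional solution of \eqref{eq} such that $\phi\in C^2(\Omega)$, $F\in C(\Omega;L^1)$, $\nabla_vF\in L^2_{\rm loc}(\Omega\times\R^3)$ and $(1+|v|)^8F$ is bounded. A \emph{sheath} is a solution on $(-\infty,0]$ which satisfies \eqref{BC} and \eqref{far}.

\smallskip

Bohm \cite{Bo} deduced from the cold-ion fluid equations that a sheath requires $u\ge1$. Fluid sheaths and their stability are by now well understood, see for instance \cite{NOS}. Duan--Yin--Zhu \cite{DYZ} treated the full Euler--Poisson system, whose criterion for a monatomic gas is $u^2\ge1+\frac53\theta$. For $\nu=0$ and a far field $F_\infty$ one has instead the kinetic Bohm criterion \cite{Ri}
\begin{equation}\label{kin}
\int_{\R^3}v_3^{-2}F_\infty\,dv\le1.
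\end{equation}
Suzuki--Takayama \cite{ST} proved that \eqref{kin} is necessary for a collisionless sheath with monotone potential, and determined when such a sheath exists; see \cite{STZ} for its stability. The integral in \eqref{kin} diverges for every Maxwellian, and the correct criterion in the presence of Coulomb collisions has been disputed in the physics literature \cite{BH,BH2}. Steady collisional problems with a self-consistent field have been solved in bounded domains, for linear collision operators in \cite{BGGV,Ba}, and near equilibrium for the Boltzmann operator by Chen--Jin \cite{CJ}. Without a field, half-space layers close to a Maxwellian are constructed for the Boltzmann equation in \cite{BCN,UYY,HJW}. A sheath is not close to one Maxwellian, since the field accelerates the ions by many thermal speeds. To our knowledge its existence for \eqref{eq} has remained open. We prove it here for small $\theta$ and all $\nu>0$, and we locate the threshold for $u$.

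\smallskip

We write $\jb{v}=(1+|v|^2)^{1/2}$, $s_+=\max\{s,0\}$ and $\ln^+s=(\ln s)_+$. The norm of $L^p(\R^3)$ is $\|\cdot\|_p$, and integrals without a stated domain are taken over the velocity space. The dependence of the positive constants $c,C$ is specified in each section. Sagdeev's cold-ion potential and the ion backflow are
\[
V(\phi)=u\sqrt{u^2-2\phi}-u^2+e^\phi-1,\qquad
\CB(x)=\int_{v_3<0}|v_3|\big(\jb{v}^2+\ln^+F\big)F\,dv.
\]

\begin{theorem}\label{thm1}
Let $\phi_b<0$, $u_1>1$, $N\ge1$ and $k=12N+14$. There are $\theta_0,C_0>0$, depending only on $\phi_b,u_1,N$, such that if $0<\theta\le\theta_0$ and
\begin{equation}\label{Bohm}
1+\tfrac53\theta+\theta^N\le u^2\le u_1^2,
\end{equation}
then a sheath exists for every $\nu>0$. With $U=\sqrt{u^2-2\phi}$, it satisfies
\begin{gather}
F\le C_0\theta^{-3/2}\Big\langle\frac{v-Ue_3}{\sqrt\theta}\Big\rangle^{-k},\qquad \sup_x\CB(x)\le\theta^{3N+1},\label{est1}\\
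\Big|\rho-\frac uU\Big|+\Big|\frac12\phi'^2-V(\phi)\Big|\le C_0\theta,\qquad \sup_{x\le y}\{\phi(y)-\phi(x)\}\le\theta^{1/4}.\label{est2}
\end{gather}
\end{theorem}

\begin{theorem}\label{thm2}
Let $\phi_b<0$ and $u_0>0$. There are $\theta_0,c,C>0$, depending only on $\phi_b,u_0$, such that every sheath with $\theta\le\theta_0$, $u\ge u_0$ and $\nu>0$ has the following properties.
\begin{enumerate}[(1)]
\item If $\delta:=1+\frac53\theta-u^2>0$, then $\sup_x\CB(x)\ge c\delta^3-e^{-c/\theta}$.
\item If $\phi$ is monotone, then $u^2\ge1-C\theta^{1/3}$.
\end{enumerate}
\end{theorem}

\begin{remark}
For small $\theta$ and $u\in[u_0,u_1]$, a sheath with $\sup\CB\le\theta^{3N+1}$ therefore exists if $u^2\ge1+\frac53\theta+\theta^N$, and does not exist if $u^2\le1+\frac53\theta-\theta^N$. If $\mu$ is cut off to $v_3\ge u/2$ and normalized, \eqref{kin} becomes $u^2\ge1+3\theta+O(\theta^2)$. Hence for $u^2=1+\alpha\theta$ with $\frac53<\alpha<3$ there is a sheath for every $\nu>0$, although even the truncated Maxwellian violates the collisionless criterion.
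\end{remark}

\begin{remark}
Our criterion concerns the state at infinity, not a sheath edge at finite distance. We do not prove uniqueness, we do not decide the range $|u^2-1-\frac53\theta|<\theta^N$, and we do not exclude all subsonic sheaths with a larger backflow.
\end{remark}

As in the linear theory of Knudsen layers \cite{BCN,HJW}, we solve the problem in a slab and use the conserved fluxes to obtain bounds independent of its length. A relative entropy flux then selects the state at infinity; entropy inequalities were used to restrict the far field of a neutral gas in \cite{BGH}. Fast ions are controlled by a barrier, a device applied to the Landau equation in \cite{Si,CSS}. Ours must also allow for a potential which is not monotone. In the thermal core the ions obey, as $\theta\to0$, a homogeneous Landau equation under a dilation of the velocities. We bound its solutions by means of the theorem of Guillen--Silvestre \cite{GS}.

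Section \ref{P} collects the tools. The slab problem is solved in Section \ref{S}. Theorems \ref{thm1} and \ref{thm2} are proved in Sections \ref{M} and \ref{Nec}.

\section{Preliminary}\label{P}

Let $\CH(K)$ be the set of functions $f\ge0$ on $\R^3$ with
\[
\int f\,dw\ge K^{-1},\qquad \int\big(\jb{w}^2+\ln^+f\big)f\,dw\le K.
\]
The Maxwellians in $\CH(K)$ form a compact family. The following facts will be used.
\begin{enumerate}[(I)]
\item One has $\|a[f]\|_\infty+\|b[f]\|_6\le C(\|f\|_1+\|f\|_2)$ and $\|b[f]\|_\infty\le C(\|f\|_1+\|f\|_\infty)$. If $f\in\CH(K)$, then $a[f](w)\ge c_K\jb{w}^{-3}\mathbb I$, see \cite{Si}. If also $f\le A\jb{w}^{-8}$, expanding the kernel gives
\begin{equation}\label{aexp}
a[f](w)=\frac{\|f\|_1}{8\pi|w|}\big\{\Pi(w)+O_{A,K}(|w|^{-1})\big\},\qquad |w|\ge1.
\end{equation}

\item With a star denoting evaluation at $w_*$,
\begin{equation}\label{weak}
\int Q(f,f)\zeta=\iint ff_*\big\{\Phi(w-w_*):\nabla^2\zeta+\dv\Phi(w-w_*)\cdot(\nabla\zeta-\nabla\zeta_*)\big\}.
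\end{equation}
This vanishes for $\zeta=1,w,|w|^2$. The entropy dissipation
\[
\mathcal D(f)=\int\frac{a[f]\nabla f\cdot\nabla f}{f}-\int f^2
\]
is nonnegative, and for $f\ne0$ it vanishes only at Maxwellians, see \cite{De}.

\item Bounded weak solutions of a uniformly parabolic equation in divergence form, with bounded coefficients and source, satisfy a local H\"older estimate. It holds up to the initial time if the initial datum is H\"older continuous \cite[Chapter III, \S10]{LSU}.

\item (Guillen--Silvestre \cite{GS}.) If $f_0\ge0$ is a nonzero Schwartz function bounded by a Maxwellian, then $\partial_tf=Q(f,f)$ has a global smooth solution with $f(0)=f_0$. It remains a Schwartz function bounded by a Maxwellian, and its Fisher information $\mathcal I(f)=\int|\nabla f|^2/f$ is nonincreasing.

\item (Leray--Schauder continuation \cite[\S11]{Am}.) Let $\mathcal C$ be a closed convex subset of a Banach space, let $\CO\subset[0,d_1]\times\mathcal C$ be relatively open, and let $\CT:\overline\CO\to\mathcal C$ be continuous with relatively compact range. Suppose that $\CT(0,\cdot)\equiv z_0$ with $(0,z_0)\in\CO$, and that $\CT(d,z)\ne z$ on $\overline\CO\setminus\CO$. Then $\CT(d_1,\cdot)$ has a fixed point.
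\end{enumerate}

For $\phi\in C^{1,1}$ and $0\le G\le C\jb{v}^{-8}$ we put
\[
\CL=v_3\partial_x-\phi'\partial_{v_3}-\nu Q(G,\cdot).
\]
The incoming boundary of $\Omega=[x_1,x_2]$ is $\{x=x_1,v_3>0\}\cup\{x=x_2,v_3<0\}$.

\begin{lemma}\label{lemK}
Let $Z\in L^2(\Omega;H^1_{\rm loc})$ and $\CL Z\in L^2(\Omega;L^2_{\rm loc})$. Then $v_3Z\in C(\Omega;L^2_{\rm loc})$. For $\zeta\in C_c^\infty(\R^3)$ and $\beta\in C^2(\R)$ with $\beta',\beta''$ bounded,
\begin{align}\label{chain}
\Big[\int v_3\beta(Z)\zeta\Big]_{x_1}^{x_2}=\int_\Omega\!\int\Big\{&\beta'(Z)\zeta\,\CL Z-\phi'\beta(Z)\partial_{v_3}\zeta\nonumber\\
&-\nu(a[G]\nabla Z-b[G]Z)\cdot\nabla(\beta'(Z)\zeta)\Big\}.
\end{align}
If in addition $Z_+\in L^1(\Omega\times\R^3)$, $Z\le0$ on the incoming boundary, and $\CL Z<0$ a.e. on $\{Z>0\}$, then $Z\le0$.
\end{lemma}

\noindent{\bf Proof.} Since $v_3Z\in L^2(\Omega;H^1_{\rm loc})$ and $\partial_x(v_3Z)\in L^2(\Omega;H^{-1}_{\rm loc})$, the function $v_3Z$ is continuous in $L^2_{\rm loc}$. Hence so is $v_3\beta(Z)$. Mollification in $x$ commutes with $v_3\partial_x$, which gives \eqref{chain} on interior intervals. It holds on $\Omega$ by continuity.

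Now let $\zeta\ge0$. Approximate $s_+$ by convex functions $\beta$ which vanish for $s\le0$ and for which $s\beta''(s)\to0$ boundedly. We obtain Kato's inequality
\begin{equation}\label{Kato}
\Big[\int v_3Z_+\zeta\Big]_{x_1}^{x_2}\le\iint_{Z>0}\zeta\,\CL Z+C\iint Z_+\big(|\nabla\zeta|+|\nabla^2\zeta|\big).
\end{equation}
The left side is nonnegative. Letting $\zeta\uparrow1$ by dilation, we see that $\{Z>0\}$ has measure zero. \hfill$\Box$

\medskip

The same argument gives a chain rule and a Kato inequality for spatially homogeneous equations.

\begin{remark}\label{remC}
Consider nonnegative solutions of $\CL F=S$ with incoming data $\mu$ or $0$. Suppose that $\phi'$, $S$ and $\jb{v}^8(F+G)$ are uniformly bounded, and that $\int G\,dv$ is bounded below. On compact subsets of $\{v_3\neq0\}$ the equation is uniformly parabolic, with $\pm x$ as time. By {\rm(III)} these solutions are equicontinuous on compact subsets of $\Omega\times\{v_3\ne0\}$, hence relatively compact in $C_{\rm loc}(\Omega;L^1)$. By \eqref{chain} their velocity gradients are bounded in $L^2_{\rm loc}$. This allows us to pass to the limit in \eqref{eq}.
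\end{remark}

The fluxes of a solution of \eqref{eq} are
\begin{gather*}
m=\int v_3F,\qquad \CE=\int v_3\Big(\frac{|v|^2}2+\phi\Big)F,\\
P=\int v_3^2F+e^\phi-\frac12\phi'^2,\qquad H=\int v_3F\ln F.
\end{gather*}
With $c_\theta=\frac32\ln(2\pi\theta)$, their values at $(\mu,0)$ are
\[
u,\qquad \CE_\mu=\tfrac12u^3+\tfrac52u\theta,\qquad P_\mu=u^2+\theta+1,\qquad H_\mu=-(c_\theta+\tfrac32)u.
\]
Let $h(s|t)=s\ln(s/t)-s+t\ge(\sqrt s-\sqrt t)^2$. The relative entropy flux is
\begin{equation}\label{J}
J=\int v_3\,h(F|\mu)\,dv+\frac1\theta\Big\{m\phi-u(e^\phi-1)+\frac u2\phi'^2\Big\}.
\end{equation}

\begin{lemma}\label{lemF}
For a solution of \eqref{eq}, the fluxes $m,\CE,P$ are constant, $H'=-\nu\mathcal D(F)$, and
\begin{equation}\label{JH}
J=H-H_\mu+\Big(c_\theta-1+\frac{u^2}{2\theta}\Big)(m-u)+\frac{\CE-\CE_\mu}\theta-\frac u\theta(P-P_\mu).
\end{equation}
In particular $J$ is nonincreasing. If $U\in C^1$ and $UU'=-\phi'$, then $\Theta=\int v_3|v-Ue_3|^2F$ satisfies
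\begin{equation}\label{Theta}
\Theta=2(\CE-m\phi)+mU^2-2U\Big(P-e^\phi+\frac{\phi'^2}2\Big),\qquad \Theta'=-2U'\int(v_3-U)^2F.
\end{equation}
\end{lemma}

\noindent{\bf Proof.} Test the equation with $1$, $|v|^2$, $v_3$ and $|v-Ue_3|^2$, and use (II) and the Poisson equation. This gives the conservation laws and the formula for $\Theta'$. Next use \eqref{chain} with $\beta(s)=(s+\gamma)\ln(s+\gamma)-\gamma\ln\gamma$, let $\zeta\uparrow1$, and then let $\gamma\downarrow0$. The term $a[F]\nabla F\cdot\nabla F/(F+\gamma)$ converges monotonically, and the drift term tends to $\int F^2$ after an integration by parts. Thus $H'=-\nu\mathcal D(F)$. The other identities follow by expanding $\ln\mu$ and $|v-Ue_3|^2$. \hfill$\Box$

\section{Existence for the truncated problem}\label{S}

In this section we solve \eqref{eq} on $[-d,0]$ with the conditions \eqref{BC} and
\begin{equation}\label{BCd}
F(-d,v)|_{v_3>0}=\mu(v),\qquad \phi'(-d)=0.
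\end{equation}
The value $\phi_d=\phi(-d)$ is left free. It is this choice which gives $J$ a sign.

We fix $\phi_b<0$, $u_1>1$ and $k\ge26$, and assume $1\le u\le u_1$. Unless otherwise stated, $c,C$ depend only on $\phi_b,u_1$. A subscript $k$ allows dependence on $k$, and a subscript $A$ allows dependence on $k$ and $A$. How small $\theta$ has to be may depend on all of these, but never on $u$, $\nu$ or $d$. Put
\[
\kappa=1-u^{-2},\qquad
\eta=\begin{cases}\theta^{1/4},&\kappa\le\theta^{1/3},\\ \theta^{1/2},&\kappa>\theta^{1/3},\end{cases}
\qquad \omega(\phi)=\max_{x\le y}\{\phi(y)-\phi(x)\}.
\]
A potential $\phi\in C^{1,1}([-d,0])$ is \emph{admissible} if $\phi(0)=\phi_b$, $\phi'(-d)=0$, $\omega(\phi)\le\eta$ and $\phi_d\le1$. We then define
\[
\psi=\phi-\phi_d,\qquad U=\sqrt{u^2-2\psi},\qquad w=\frac{v-Ue_3}{\sqrt\theta},\qquad f(x,w)=\theta^{3/2}F(x,v).
\]
Note that $\phi\ge\phi_b-\eta$ and $\psi\le\eta$. Thus $u-C\eta\le U\le\bar U$, with $\bar U$ depending only on $\phi_b,u_1$. A solution of \eqref{eq}, \eqref{BC}, \eqref{BCd} is \emph{$A$-admissible} if $\phi$ is admissible and $f\le A\jb{w}^{-k}$.

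\begin{theorem}\label{thm3}
There are $A,\theta_0>0$, depending only on $\phi_b,u_1,k$, such that for $\theta\le\theta_0$, $1\le u\le u_1$, $\nu>0$ and $d>0$ there is an $A$-admissible solution which is even in $(v_1,v_2)$.
\end{theorem}

\subsection{A priori estimates from the fluxes}

Let $\epsilon=\theta^{k/2-3}$ and
\[
V_d(\psi)=u\sqrt{u^2-2\psi}-u^2+e^{\phi_d}(e^\psi-1).
\]

\begin{lemma}\label{lemA}
There is $K$, depending only on $\phi_b,u_1$, such that for each $A$ and all small $\theta$ every $A$-admissible solution satisfies
\begin{gather}
\int_{v_3<0}|v_3|\big\{\jb{v}^2(F+\mu)+h(F|\mu)\big\}dv\le\epsilon,\label{tail}\\
|m-u|+|\CE-\CE_\mu-m\phi_d|+|P-P_\mu-e^{\phi_d}+1|\le3\epsilon,\qquad J\le-c\phi_d^2/\theta,\label{flux}\\
\rho=u/U+O_A(\theta),\qquad \tfrac12\phi'^2=V_d(\psi)+O_A(\theta),\label{cold}\\
\phi_d\le\theta^2,\qquad \omega(\phi)<\eta,\qquad |U'|\le C,\qquad f(x,\cdot)\in\CH(K).\label{strict}
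\end{gather}
Moreover, for each $\delta>0$, and for $\theta$ small in terms of $\delta$ as well,
\begin{equation}\label{length}
U(x)\le u+\delta\quad\text{for }x\le-C\delta^{-3/2}.
\end{equation}
\end{lemma}

\noindent{\bf Proof.} {\it Step 1. The fluxes.} For $v_3\le0$ we have $F\le C_A\theta^{(k-3)/2}\jb{v}^{-k}\le1$. There $h(F|\mu)\le C\theta^{-1}\jb{v}^2F+\mu$, and \eqref{tail} follows. Evaluating $m,\CE,P$ at $x=-d$ gives the first part of \eqref{flux}.

Let $X=\int_{v_3<0}|v_3|h(F|\mu)$ at $x=-d$. By \eqref{tail} and the Cauchy--Schwarz inequality, $|m-u|\le\sqrt{2\epsilon X}$. Since $\phi_b-1\le\phi_d\le1$,
\[
J(-d)=-X+\frac{(m-u)\phi_d}{\theta}-\frac u\theta(e^{\phi_d}-1-\phi_d)\le\Big(\frac{\epsilon}{2\theta^2}-\frac{2c}{\theta}\Big)\phi_d^2\le-\frac c\theta\phi_d^2.
\]
As $J$ is nonincreasing, \eqref{flux} is proved. By \eqref{J} and \eqref{tail},
\begin{equation}\label{zero}
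\text{if }\phi(x_0)=0,\quad\text{then }J(x_0)\ge-\epsilon\text{ and hence }\phi_d^2\le\epsilon.
\end{equation}
If $\phi_d>0$, such a point $x_0$ exists. So $\phi_d\le\theta^2$ in all cases.

\smallskip
\noindent{\it Step 2. The cold-ion relations.} By \eqref{flux},
\[
\tfrac52u\theta+O(\epsilon)=\CE-m(\tfrac12u^2+\phi_d)=\frac12\int v_3(|v|^2-U^2)F=\sqrt\theta\,U^2\!\int w_3f+O_A(\theta).
\]
Since $m=U\rho+\sqrt\theta\int w_3f$, we obtain $\rho=u/U+O_A(\theta)$. Computing $\Theta$ from \eqref{Theta} and \eqref{flux}, and also directly, we find
\begin{equation}\label{Th2}
\begin{split}
\Theta&=U\big(2V_d(\psi)-\phi'^2\big)+(5u-2U)\theta+O(\epsilon),\\
\Theta&=\theta U\int|w|^2f+O_A(\theta^{3/2}).
\end{split}
\end{equation}
This completes \eqref{cold}, and shows that $|U'|=|\phi'|/U\le C$.

\smallskip
\noindent{\it Step 3. The shape of the potential.} Let $q(\psi)=\psi+\ln(U/u)$. Then $q(0)=0$, $q'(0)=\kappa\ge0$, $q''=-2U^{-4}$, and
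\begin{equation}\label{phi2}
V_d'(\psi)=\frac uU\big(e^{\phi_d+q(\psi)}-1\big),\qquad \phi''=V_d'(\psi)+O_A(\theta).
\end{equation}
In particular $q$ is increasing for $\psi\le0$, and $q\le\kappa\psi-c\psi^2$. Integrating and using $\phi_d\le\theta^2$, we get
\begin{equation}\label{Vb}
\begin{aligned}
V_d(\psi)&\ge c|\psi|^3-C\theta^2&&\text{for }\psi\le0,\\
V_d(\psi)&\le C\theta^2+C\kappa\psi^2-c\psi^3&&\text{for }0\le\psi\le\eta.
\end{aligned}
\end{equation}
By \eqref{cold} and \eqref{Vb}, $|\phi'|\ge c\delta^{3/2}$ where $\psi\le-\delta$. Once $\psi$ has reached $-\delta$, it therefore decreases at least at this rate up to the wall. This proves \eqref{length}.

If $\psi_1=\psi(x_1)\le0$ and $\phi''(x_1)\ge0$, then \eqref{phi2} gives
\begin{equation}\label{min}
\phi_d+q(\psi_1)\ge-C_A\theta,\quad\text{and so}\quad|\psi_1|\le C_A\sqrt\theta,\quad \phi_d\ge-C_A\theta.
\end{equation}
Suppose that $\omega(\phi)=\eta$, say $\phi(x_2)-\phi(x_1)=\eta$ with $x_1<x_2$. Then $x_1$ minimizes $\phi$ on $[-d,x_2]$, and $x_2$ maximizes it on $[x_1,0]$. Since $\phi'(-d)=0$, \eqref{min} applies at $x_1$. It gives $\phi(x_2)\ge-C_A\sqrt\theta>\phi_b$, so that $x_2<0$, $\phi'(x_2)=0$ and $\phi''(x_2)\le0$. Put $\psi_2=\psi_1+\eta$.

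{\it Case 1.} If $\kappa\le\theta^{1/3}$, then $\eta=\theta^{1/4}$ and $\eta/2\le\psi_2\le\eta$. By \eqref{Vb}, $V_d(\psi_2)\le-c\theta^{3/4}$, which contradicts \eqref{cold}.

{\it Case 2.} If $\kappa>\theta^{1/3}$, then $\eta=\theta^{1/2}$ and $q'\ge\kappa/2$ for $\psi\le\eta$. Hence $q(\psi_2)-q(\psi_1)\ge\frac12\theta^{5/6}$. But \eqref{phi2} at $x_2$ and \eqref{min} bound this difference by $C_A\theta$.

Both cases are impossible, so $\omega(\phi)<\eta$.

\smallskip
\noindent{\it Step 4. Temperature and entropy.} We claim that $V_d(\psi(x'))\le C\theta$ whenever $\phi'(x')=0$. If $\psi(x')\ge0$, this follows from \eqref{Vb}, because $\min\{\kappa^3,\kappa\eta^2\}\le\theta$. If $\psi(x')<0$, apply \eqref{min} at a minimum point $x_1$ of $\phi$ on $[-d,x']$. Then $V_d'\ge-C_A\theta$ on $[\psi_1,0]$, whence $V_d(\psi(x'))\le C_A\theta^{3/2}\le\theta$. This proves the claim, and \eqref{Th2} gives $\Theta(x')\le C\theta$.

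Given $x$, let $x'$ be the last critical point of $\phi$ in $[-d,x]$. Then $U$ is monotone on $[x',x]$. By \eqref{Theta} and \eqref{Th2}, $|\Theta'|\le C|U'|(\Theta+\theta)$. Gronwall's inequality yields $\Theta(x)\le C\theta$, that is, $\int|w|^2f\le C$.

Finally, the quantity
\[
H+\tfrac32m\ln\theta=U\int f\ln f+O_A(\sqrt\theta)
\]
is nonincreasing, and $f\le1$ at $x=-d$. Hence $\int f\ln f\le1$ for all $x$. Since $-f\ln f\le|w|^2f+e^{-|w|^2}$, we get $\int f\ln^+f\le C$. Together with \eqref{cold}, this shows that $f\in\CH(K)$. \hfill$\Box$

\medskip

From now on $K$ is fixed, and so large that $M_{1,0,1}\in\CH(K)$.

\subsection{A barrier for the fast ions}

\begin{lemma}\label{lemB}
There is $C_1>1$, independent of $A$, and for each $A$ there is $R(A)\ge1$, such that the following holds for small $\theta$. If $\phi$ is admissible, $0\le\theta^{3/2}G\le A\jb{w}^{-k}$ and $\int G\,dv\ge(2K)^{-1}$, then there is a function $\Psi$, locally Lipschitz in $x$ and smooth in $v$, with
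\[
\jb{w}^{-k}\le\Psi\le C_1\jb{w}^{-k},\qquad \CL\Psi>0\quad\text{a.e. on }\{|w|\ge R(A)\}.
\]
\end{lemma}

\noindent{\bf Proof.} Write $r=|v-Ue_3|$ and $\mathsf T=v_3\partial_x-\phi'\partial_{v_3}$. The function $\ell(x)=\max_{[x,0]}\phi$ is Lipschitz and nonincreasing, and $0\le\ell-\phi\le\eta$. For $r\le\frac14$ we have $v_3\ge\frac12$, and we define
\[
\sigma(\xi)=\sqrt{\xi^2-2(\ell-\phi)},\qquad E=v_1^2+v_2^2+\big(\sigma(v_3)-\sigma(U)\big)^2.
\]
Since $\mathsf T$ annihilates $v_3^2+2\phi$ and $U^2+2\phi$,
\[
\mathsf TE=2v_3\ell'\,\frac{(\sigma(v_3)-\sigma(U))^2}{\sigma(v_3)\sigma(U)}\le0.
\]
Also $\sigma'=1+O(\eta)$ and $\sigma''=O(\eta)$, so that
\begin{equation}\label{E}
E=r^2(1+O(\eta)),\quad \nabla E=2(v-Ue_3)+O(\eta r),\quad \nabla^2E=2\mathbb I+O(\eta).
\end{equation}
Take a smooth nonincreasing $\chi$ with $\chi=1$ on $[0,\frac1{64}]$ and $\chi=0$ on $[\frac1{25},\infty)$. Set
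\[
\Psi_1=\chi(E)(1+E/\theta)^{-k/2},\qquad \Psi_2=\theta^{k/2}S^{-k/2},\qquad S=L+|v|^2+2\psi,
\]
where $\Psi_1=0$ for $r>\frac14$, and the constant $L$ is chosen so that $S\ge(k+2)\bar U^2$. Then $\mathsf T\Psi_1\ge0$ and $\mathsf T\Psi_2=0$.

Let $|w|\ge1$ and $\Pi=\Pi(w)$. Since $|\Pi v|=U|\Pi e_3|\le\bar U$,
\[
\Pi:\nabla^2\Psi_2=\frac{\Psi_2}{S}\Big(-2k+k(k+2)\frac{|\Pi v|^2}{S}\Big)\le-k\frac{\Psi_2}S.
\]
For $r\le\frac1{10}$ we have $\Psi_2\le C_k\Psi_1$, and \eqref{E} gives
\[
\Pi:\nabla^2\Psi_1=\big(-2k+O_k(\eta)\big)\frac{\Psi_1}{\theta+E}.
\]
For $\frac1{10}\le r\le\frac14$ we have $\Psi_1+|\nabla^2\Psi_1|\le C_k\theta^{k/2}$. Choose $L'$ large in terms of $k$, and put $\Psi=\Psi_1+L'\Psi_2$. Then $c_k\jb{w}^{-k}\le\Psi\le C_k\jb{w}^{-k}$ everywhere, and for $|w|\ge1$
\[
\Pi:\nabla^2\Psi\le-c_kr^{-2}\Psi,\qquad |\nabla^2\Psi|\le C_kr^{-2}\Psi.
\]
By \eqref{aexp}, scaling, and $G\le Ar^{-3}|w|^{3-k}$, we conclude that
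\begin{equation}\label{super}
Q(G,\Psi)\le\big(-c_k+C_A|w|^{-1}\big)r^{-3}\Psi.
\end{equation}
This is negative for $|w|\ge R(A)$. It remains to multiply $\Psi$ by a constant. \hfill$\Box$

\subsection{A priori $L^\infty$ estimate in the thermal core}

For $U\in[1,\bar U]$ let $D_U={\rm diag}(1,1,U)$. For $g=g(z)$ put $g^U(w)=g(D_Uw)$. The limit $\theta\to0$ will lead to the equation
\begin{equation}\label{lim}
\partial_tg=U^{-1}Q(g^U,g^U)(D_U^{-1}z)=\nabla\cdot\big(a_U[g]\nabla g-b_U[g]g\big),\qquad U=U(t).
\end{equation}
Here $a_U[g]$ is the convolution of $g$ with $U^{-2}D_U\Phi(D_U^{-1}z)D_U$. Moreover $b_U=\dv a_U$ and $\dv b_U[g]=-g/U$.

\begin{definition}
A limit solution is a pair $(U,g)$ on $[-T,0]$ with $0\le T<\infty$, or on $(-\infty,0]$ with $T=\infty$, having the following properties. The function $U$ is Lipschitz and nondecreasing with values in $[1,\bar U]$; we write $U_-=\inf U$. The function $g$ is a continuous weak solution of \eqref{lim}, with $\nabla g\in L^2_{\rm loc}$, $\sup\jb{z}^kg<\infty$ and $g^{U(t)}(t)\in\CH(K)$. If $T<\infty$, then $g^{U_-}(-T)=M_{1,0,1}$.
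\end{definition}

The point of the next lemma is that its constants do not depend on $\sup\jb{z}^kg$.

\begin{lemma}\label{lemL}
There are $B_1,\delta_0>0$ and, for each $\tau>0$, a constant $B_2(\tau)\ge B_1$, depending otherwise only on $\phi_b,u_1,k$, such that for every limit solution:
\begin{enumerate}[(1)]
\item if $U$ is constant, then $g\le B_1\jb{z}^{-k}$;
\item if $U(t)\le U_-+\delta_0$ for $t\le-\tau$, then $g(0,z)\le B_2(\tau)\jb{z}^{-k}$.
\end{enumerate}
\end{lemma}

\noindent{\bf Proof.} By (I) and (III), limit solutions with a common bound for $\jb{z}^kg$ are locally equicontinuous. One can pass to the limit in them as in Remark \ref{remC}.

\smallskip
\noindent{\it Step 1. Constant $U$.} Mass, momentum and energy are conserved. The entropy of $g^U$ relative to the Maxwellian with these moments is nonincreasing. If $T<\infty$, it vanishes initially. If $T=\infty$, some translates $g(t_j+\cdot)$ with $t_j\to-\infty$ converge to a solution of constant entropy, which is Maxwellian by (II). Thus the relative entropy tends to zero at $-\infty$. In both cases $g^U$ is a Maxwellian in $\CH(K)$, and (1) follows.

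\smallskip
\noindent{\it Step 2. Almost constant $U$.} Let $B'=2\bar U^kB_1$ and $\CN(t)=\sup_{s\le t,\,z}\jb{z}^kg(s,z)$. We claim that for every $A'$ there is $\delta(A')>0$ such that
\begin{equation}\label{boot}
\CN(t_1)\le A',\quad U(t_1)\le U_-+\delta(A')\quad\Longrightarrow\quad\CN(t_1)\le B'.
\end{equation}
As in \eqref{super}, \eqref{aexp} provides $R'=R'(A')$ such that $Q(g^U,\jb{w}^{-k})\le-c_k\jb{w}^{-k-3}$ for $|w|\ge R'$ and $t\le t_1$. If $\delta(A')$ is small enough, then
\[
g\le2B_1\jb{z}^{-k}\qquad\text{for }|z|\le\bar UR',\ t\le t_1.
\]
Otherwise a sequence of time translates would converge to a limit solution with constant $U$ which violates (1).

Put $Z=g-2B_1\jb{D_{U(t)}^{-1}z}^{-k}$ and $Y=\int Z_+$. The subtracted function is nondecreasing in $t$, and $Z\le0$ where $|D_U^{-1}z|\le R'$. Kato's inequality and the Cauchy--Schwarz inequality give
\[
Y'\le-c_k\int_{Z>0}\jb{z}^{-k-3},\qquad Y\le A'\int_{Z>0}\jb{z}^{-k}\le CA'\Big(\int_{Z>0}\jb{z}^{-k-3}\Big)^{1/2}.
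\]
So $Y'\le-c_{A'}Y^2$ for $t\le t_1$. Either $Y(-T)=0$, or $Y$ is bounded on $(-\infty,t_1]$. In both cases $Y=0$, which proves \eqref{boot}.

For a large $C'$ depending on $g$, the function $e^{C't}\jb{z}^{-k}$ is a supersolution of the linear equation with coefficients $a_U[g]$, $b_U[g]$. Hence $\CN$ is continuous. By \eqref{boot} with $A'=\CN(0)$, we have $\CN\le B'$ near the left end of the time interval. With $\delta_0=\delta(2B')$, continuity and \eqref{boot} now give
\begin{equation}\label{up}
\CN(t)\le B'\quad\text{whenever }U(t)\le U_-+\delta_0.
\end{equation}

\smallskip
\noindent{\it Step 3. A starting time.} Assume the hypothesis of (2). In the rest of this proof $c,C$ may depend also on $k$ and $\tau$. There is $t_0\in[-\tau-1,0]$ with
\begin{equation}\label{start}
g(t_0,z)\le B'\jb{z}^{-k},\qquad \mathcal I(g(t_0))\le C.
\end{equation}
If $T\le\tau+1$, take $t_0=-T$. Otherwise \eqref{up} applies on $[-\tau-1,-\tau]$, where it bounds $a_U[g]$, $b_U[g]$ and $\dv b_U[g]$. Multiply \eqref{lim} by $\jb{z}^3\ln g$, regularized as in Lemma \ref{lemF}, and integrate by parts. By (I),
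\[
c\int_{-\tau-1}^{-\tau}\mathcal I(g)\,dt\le\int_{-\tau-1}^{-\tau}\!\int\jb{z}^3\frac{a_U[g]\nabla g\cdot\nabla g}{g}\le C\sup_{t\le-\tau}\int\jb{z}^3g(1+|\ln g|)\le C.
\]
This gives \eqref{start}.

\smallskip
\noindent{\it Step 4. Piecewise constant dilations.} Let $\gamma>0$ be small. Take a nondecreasing step function $\hat U$ on $[t_0,0]$, with values in $[1,\bar U]$ and $|\hat U-U|\le\gamma$. Multiply $g(t_0)$ by the square of a cut-off function and convolve with a narrow Gaussian. This produces a Schwartz function $\hat g_0$, bounded by a Maxwellian, with
\[
\hat g_0\le C\jb{z}^{-k},\qquad \mathcal I(\hat g_0)\le C,\qquad \|\jb{z}^2(\hat g_0-g(t_0))\|_2\le\gamma.
\]
Applying (IV) on each step, we obtain a solution $\hat g$ of \eqref{lim}, with $\hat U$ in place of $U$ and $\hat g(t_0)=\hat g_0$. Denote its coefficients by $\hat a,\hat b$. We bound $\hat g$ independently of $\gamma$.

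By (IV), $\int|D_{\hat U}\nabla\hat g|^2/\hat g$ is nonincreasing on each step. At a jump from $\hat U_1$ to $\hat U_2$ it grows at most by the factor $(\hat U_2/\hat U_1)^2$. The product of these factors is at most $\bar U^2$. Hence $\mathcal I(\hat g)\le C$, and Sobolev's inequality gives $\|\hat g\|_3\le C$. As mass is conserved, $|z|^{-1}*\hat g\le C$. By \eqref{weak},
\[
\frac d{dt}\int\jb{z}^{12}\hat g\le C\iint\frac{\jb{z}^{10}+\jb{z_*}^{10}}{|z-z_*|}\hat g\hat g_*\le C\int\jb{z}^{12}\hat g.
\]
So this moment is bounded. By (I) and H\"older's inequality,
\[
c\jb{z}^{-3}\mathbb I\le\hat a\le C\mathbb I,\qquad \|\jb{z}^3\hat g\|_2^2\le\|\jb{z}^{12}\hat g\|_1^{1/2}\|\hat g\|_3^{3/2}\le C.
\]
We now use the iteration of Alikakos \cite{Al}. For $p\ge2$ let $\xi=\jb{z}^{-3/2}\hat g^{p/2}$. Then
\begin{align*}
\frac d{dt}\int\hat g^p&\le-2\int\hat a\nabla\hat g^{p/2}\cdot\nabla\hat g^{p/2}+p\int\hat g^{p+1}\\
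&\le-c\|\nabla\xi\|_2^2+C\|\xi\|_2^2+Cp\|\xi\|_4^2\le Cp^{10}\|\xi\|_1^2.
\end{align*}
The last step uses $\|\xi\|_2\le C\|\nabla\xi\|_2^{3/5}\|\xi\|_1^{2/5}$ and $\|\xi\|_4\le C\|\nabla\xi\|_2^{9/10}\|\xi\|_1^{1/10}$. Thus $Y_p=\sup_t\int\hat g^p$ satisfies $Y_p\le C^p+Cp^{10}Y_{p/2}^2$. Iterating over $p=2^j$ gives $\|\hat g\|_\infty\le C$. Now $e^{Ct}\jb{z}^{-k}$ is a supersolution, and therefore
\begin{equation}\label{hat}
\hat g\le C\jb{z}^{-k}\qquad\text{on }[t_0,0].
\end{equation}

\smallskip
\noindent{\it Step 5. Convergence.} The difference $y=\hat g-g$ solves
\[
\partial_ty=\nabla\cdot(\hat a\nabla y-\hat by+S),\qquad S=(\hat a-a_U[g])\nabla g-(\hat b-b_U[g])g.
\]
Let $Y=\int\jb{z}^4y^2$. By (I), $\|\hat a-a_U[g]\|_\infty+\|\hat b-b_U[g]\|_6\le C_g(\sqrt Y+\gamma)$. Multiply the equation by $\jb{z}^4y$, and integrate the term containing $\hat b$ by parts. Using \eqref{hat} and the lower bound for $\hat a$, we get
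\[
Y'\le CY+C\int\jb{z}^7|S|^2\le C_g\Big(1+\int\jb{z}^7|\nabla g|^2\Big)(Y+\gamma^2).
\]
The last integral is integrable on $[t_0,0]$, as one sees by multiplying \eqref{lim} by $\jb{z}^{10}g$. Hence $Y(0)\to0$ as $\gamma\to0$, and (2) follows from \eqref{hat}. \hfill$\Box$

\medskip

The collision frequency of the thermal ions is $\lambda=\nu\theta^{-3/2}$.

\begin{lemma}\label{lemCore}
There are $\lambda_*,\tau_*,\theta_1>0$, depending only on $\phi_b,u_1,k$, with the following property. Put $B=2B_1$ if $\lambda\ge\lambda_*$ and $B=2B_2(\tau_*)$ if $\lambda<\lambda_*$, and let $A=C_1B$. If $\theta\le\theta_1$, every $A$-admissible solution satisfies
\begin{equation}\label{core}
f(x,w)<B\jb{w}^{-k}\qquad\text{for }x\in[-d,0],\ |w|\le R(A).
\end{equation}
\end{lemma}

\noindent{\bf Proof.} Fix $B$, and suppose that \eqref{core} fails at points $(x_n,w_n)$ for a sequence of $A$-admissible solutions with $\theta_n\to0$. For $v_3>0$ introduce
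\[
t=\lambda_n(x-x_n),\qquad z=\Big(w_1,w_2,\frac{v_3^2-U_n^2}{2\sqrt{\theta_n}}\Big),\qquad g_n(t,z)=f_n(x,w).
\]
The variable $z$ is constant along characteristics. Also $z_3=U_nw_3+\frac12\sqrt{\theta_n}\,w_3^2$ and $\partial z_3/\partial w_3=v_3$. Therefore
\[
\partial_tg_n=\nabla_z\cdot\Big\{v_3^{-1}D_{v_3}\big(a[f_n]D_{v_3}\nabla_zg_n-b[f_n]g_n\big)\Big\},\qquad -T_n\le t\le0,
\]
where $T_n=\lambda_n(x_n+d_n)$, and $g_n=M_{1,0,1}(w)$ at $t=-T_n$. On bounded sets of $z$ this equation is uniformly parabolic for large $n$. By (III) we may assume that $T_n\to T\in[0,\infty]$ and that $g_n\to g$ locally uniformly. We may also assume that $u_n$ converges and that $\lambda_n\to\lambda_\infty\in[0,\infty]$.

If $\lambda_\infty>0$, then $|dU_n/dt|\le C/\lambda_n$ by \eqref{strict}. A subsequence of $U_n$ thus converges locally uniformly to a Lipschitz function $U$. It is nondecreasing because $\eta_n\to0$, and it is constant if $\lambda_\infty=\infty$. If $\lambda_\infty=0$, then \eqref{length} shows that $U_n(t)\to\lim u_n$ for $-T<t<0$, and we let $U$ be this constant. In every case the coefficients converge for a.e. $t$, and $(U,g)$ is a limit solution.

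Along a subsequence $D_{U_n(x_n)}w_n\to z_0$, where $|z_0|\ge\lim|w_n|$. Hence
\begin{equation}\label{viol}
g(0,z_0)\ge B\jb{z_0}^{-k}.
\end{equation}
For $B=2B_1$ and $\lambda_\infty=\infty$ this contradicts Lemma \ref{lemL}(1). So there is $\lambda_*$ such that the assertion holds for $\lambda\ge\lambda_*$ and small $\theta$.

Next put $\tau_*=C\delta_0^{-3/2}\lambda_*$, with the constant $C$ of \eqref{length}, which does not depend on $A$. If $\lambda_n<\lambda_*$ for all $n$, then $U(t)\le U_-+\delta_0$ for $t\le-\tau_*$. For $B=2B_2(\tau_*)$, \eqref{viol} contradicts Lemma \ref{lemL}(2). \hfill$\Box$

\subsection{Proof of Theorem \ref{thm3}}

Fix $\nu,d_1>0$. Take $B$ and $A=C_1B$ from Lemma \ref{lemCore}, put $R=R(A)$, and let $\theta$ be small. Since $A$ takes only two values, the larger one will serve for all $\nu$. We continue the solution in the length $d\in[0,d_1]$.

\smallskip
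\noindent{\it Step 1. The setting.} Consider pairs $(f,\varphi)$, where $f\in C([-1,0];L^1)$ is continuous on $[-1,0]\times\{|w|\le R\}$ and $\varphi\in C^1([-1,0])$. With the sum of the three corresponding norms they form a Banach space. Let $\mathcal C$ be the closed convex set of pairs for which $f$ is even in $(w_1,w_2)$ and
\[
0\le f\le A\jb{w}^{-k},\qquad \varphi(0)=\varphi'(-1)=0,\qquad {\rm Lip}\,\varphi'\le e^2+A\|\jb{w}^{-k}\|_1.
\]
To $(d,f,\varphi)$ we attach $\phi(x)=\phi_b+d^2\varphi(x/d)$, so that $\omega(\phi)=d^2\omega(\varphi)$ and $\phi_d=\phi_b+d^2\varphi(-1)$. Let $\CO\subset[0,d_1]\times\mathcal C$ be the relatively open set where
\[
\omega(\phi)<\eta,\qquad \phi_d<1,\qquad \int f\,dw>\frac1{2K},\qquad f<B\jb{w}^{-k}\ \text{ for }|w|\le R.
\]
On $\overline\CO$ the potential is admissible. For $d>0$ we put $G(x,v)=\theta^{-3/2}f(x/d,w)$.

\smallskip
\noindent{\it Step 2. The linear problem.} Let $\Lambda$ be large in terms of $\theta,\nu,A,d_1$. For $d>0$ we solve
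\begin{equation}\label{lin}
\CL F+\Lambda F=\Lambda G,\qquad F(-d,v)|_{v_3>0}=\mu,\qquad F(0,v)|_{v_3<0}=0.
\end{equation}
If $\zeta\in C_c^\infty([-d,0]\times\R^3)$ vanishes on the outgoing boundary, integration by parts gives
\[
\iint\jb{v}^4\zeta\,(\CL+\Lambda)\zeta+\int_{\rm in}|v_3|\jb{v}^4\zeta^2\ge\frac12\iint\jb{v}^4\big(\zeta^2+\nu a[G]\nabla\zeta\cdot\nabla\zeta\big)+\frac12\int_{\rm in}|v_3|\jb{v}^4\zeta^2,
\]
where ``in'' denotes the incoming boundary. Thus the weak form of \eqref{lin} is coercive on test functions. Lions' version of the Lax--Milgram theorem \cite[Chapter III]{Li} yields a solution with $\jb{v}^2F\in L^2$ and $\nabla_vF\in L^2_{\rm loc}$. In particular $F$ is integrable. By Lemma \ref{lemK} it is unique and nonnegative, and so it is even in $(v_1,v_2)$. Since $(\CL+\Lambda)\jb{v}^{-k}\ge\frac12\Lambda\jb{v}^{-k}$, the same lemma bounds $\jb{v}^kF$ uniformly on $\overline\CO$.

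\smallskip
\noindent{\it Step 3. The map.} Define $\CT(d,f,\varphi)=(\tilde f,\tilde\varphi)\in\mathcal C$ by
\[
\tilde f(x/d,w)=\min\big\{\theta^{3/2}F(x,v),A\jb{w}^{-k}\big\},\qquad \tilde\varphi''=e^{\phi_b+d^2\varphi}-\int\tilde f\,dw,
\]
with $\tilde\varphi(0)=\tilde\varphi'(-1)=0$. For $d=0$ take $\tilde f=M_{1,0,1}\mathbf 1_{\{w_3>-u/\sqrt\theta\}}$.

The ball $|w|\le R$ lies in $\{v_3\ge\frac12\}$. By Remark \ref{remC} and uniqueness, $\CT$ has relatively compact range and is continuous for $d>0$. As $d\to0$, the H\"older estimate up to the incoming boundary shows that $F\to\mu\mathbf 1_{\{v_3>0\}}$ uniformly on compact subsets of $\{v_3\ne0\}$. Hence $\CT$ is continuous also at $d=0$. There it is a constant $z_0$. Moreover $(0,z_0)\in\CO$, because $M_{1,0,1}\le B_1\jb{w}^{-k}$ by Lemma \ref{lemL}(1).

\smallskip
\noindent{\it Step 4. The fixed points.} Let $(d,f,\varphi)\in\overline\CO$ be a fixed point with $d>0$. Then $G\le F$, so $\CL F\le0$. Since $B<A$, we have $F=G$ for $|w|\le R$. With $\Psi$ from Lemma \ref{lemB}, the function $Z=\theta^{3/2}F-B\Psi$ is nonpositive for $|w|\le R$ and on the incoming boundary. It satisfies $\CL Z<0$ for $|w|\ge R$. Lemma \ref{lemK} gives
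\[
\theta^{3/2}F\le B\Psi\le A\jb{w}^{-k}.
\]
So $F=G$ everywhere, and $(F,\phi)$ is an $A$-admissible solution. By Lemmas \ref{lemA} and \ref{lemCore}, the fixed point lies in $\CO$. Now (V) provides a fixed point for $d=d_1$, and Theorem \ref{thm3} follows. \hfill$\Box$

\section{Proof of Theorem \ref{thm1}}\label{M}

We keep the conventions of Section \ref{S}, with $k=12N+14$. The momentum flux and the energy per ion of the neutral state $(M_{s,u/s,\theta s^{2/3}},\ln s)$ are
\begin{equation}\label{pe}
\fp(s)=s+\theta s^{5/3}+\frac{u^2}s,\qquad \fe(s)=\ln s+\frac52\theta s^{2/3}+\frac{u^2}{2s^2}.
\end{equation}
They satisfy $\fp'=s\fe'$, $\fp(1)=P_\mu$ and $u\fe(1)=\CE_\mu$.

\smallskip
\noindent{\it Step 1. The limit $d\to\infty$.} By Remark \ref{remC}, a sequence of the solutions of Theorem \ref{thm3} with $d\to\infty$ converges to a solution $(F,\phi)$ of \eqref{eq}, \eqref{BC} on $(-\infty,0]$. We may assume that $\phi_d\to\phi_*$. The bounds $f\le A\jb{w}^{-k}$, $\psi\le\eta$, $\omega(\phi)\le\eta$ and $f\in\CH(K)$ persist. So do \eqref{tail}--\eqref{cold}, and hence \eqref{zero}, with $\phi_*$ in place of $\phi_d$. It remains to identify the behaviour at $-\infty$.

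\smallskip
\noindent{\it Step 2. The limit states are constant.} Let $x_n\to-\infty$. A subsequence of $(F,\phi)(x_n+\cdot)$ converges to a solution $(\bar F,\bar\phi)$ on $\R$. Since $H$ is bounded and monotone, the entropy flux of $\bar F$ is constant. By Lemma \ref{lemF} and (II), $\bar F(x,\cdot)$ is a Maxwellian for every $x$. So $\bar F$ is constant along characteristics. By evenness,
\[
\ln\bar F=\alpha_0(x)+\alpha_1(x)v_3-\alpha_2(x)\big(\tfrac12|v|^2+\bar\phi(x)\big).
\]
Evaluate this on the two characteristics $v=\pm\sqrt{2(E-\bar\phi)}\,e_3$, where $E>\sup\bar\phi$ is arbitrary. We find that $\alpha_0-\alpha_2E$ and $\alpha_1^2(E-\bar\phi)$ do not depend on $x$. Since $m>0$ forces $\alpha_1>0$, the functions $\alpha_0,\alpha_1,\alpha_2,\bar\phi$ are constant. By the Poisson equation,
\[
\bar F=M_{\bar\rho,\bar u,\bar\theta},\qquad \bar\phi=\ln\bar\rho,\qquad \bar\rho\bar u=m.
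\]
This state has the fluxes $m,\CE,P$, and its relative entropy flux is $\bar J=J(-\infty)\le0$.

\smallskip
\noindent{\it Step 3. Use of the Bohm criterion.} Put $\alpha=m/u=1+O(\epsilon)$ and $s=u/\bar u$, so that $\bar\rho=\alpha s$. From $\bar\phi\le\theta^2+\eta$ we get $s\le2$. With $\vartheta=\bar\theta/\theta$, Gaussian integration gives
\[
\int v_3h(\bar F|\mu)=m\Big\{\ln\bar\rho-\frac52+\frac{(\bar u-u)^2}{2\theta}+\Big(\frac52-s\Big)\vartheta-\frac32\ln\vartheta\Big\}+u.
\]
Let $y=(5-2s)\vartheta/3$. Inserting the last formula in \eqref{J}, we obtain
\begin{equation}\label{JW}
\frac\theta u\bar J=(1+\theta)h(\alpha|1)+\frac32\theta\alpha(y-1-\ln y)+\alpha W(s),
\end{equation}
where
\[
W(s)=\frac{u^2}2\Big(1-\frac1s\Big)^2+(1+\theta)\ln s-s+1+\frac32\theta\ln\frac{5-2s}3.
\]
We have $W(1)=0$ and
\[
W'(s)=\frac{s-1}{s^3}\Big(u^2-s^2-\frac{5\theta s^2}{5-2s}\Big).
\]
The last factor is decreasing on $(0,2]$ with bounded derivative. By \eqref{Bohm} it is at least $\theta^N$ at $s=1$. Hence $W(s)>0$ for $0<s\le1+c\theta^N$, $s\neq1$. If $s\le1+c\theta^N$, then \eqref{JW} and $\bar J\le0$ force $\alpha=y=s=1$. This means that $(\bar F,\bar\phi)=(\mu,0)$.

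\smallskip
\noindent{\it Step 4. Exclusion of a compressed state.} Suppose that $s>1+c\theta^N$. Then $\bar\phi=\ln(\alpha s)>0$, so $\phi$ vanishes somewhere. By \eqref{zero} and the monotonicity of $J$, we have $\phi_*^2\le\epsilon$ and $-\epsilon\le\bar J\le0$. Put $\epsilon_1=\sqrt\epsilon/\theta=\theta^{3N+1}$. From \eqref{flux} and \eqref{JH},
\[
|\CE-\CE_\mu|+|P-P_\mu|\le C\sqrt\epsilon,\qquad |H(-\infty)-H_\mu|\le C\epsilon_1.
\]
Since $H(-\infty)=m\{\ln\bar\rho-\frac32\ln(2\pi\bar\theta)-\frac32\}$, it follows that $\bar\theta=\theta s^{2/3}(1+O(\epsilon_1))$. The identities $P=\bar\rho(\bar u^2+\bar\theta+1)$ and $\CE=m(\frac12\bar u^2+\frac52\bar\theta+\ln\bar\rho)$ then give
\[
|\fp(s)-\fp(1)|+|\fe(s)-\fe(1)|\le C\epsilon_1.
\]
On the other hand $\fp''\ge\frac14$ on $[1,2]$. Therefore
\begin{align*}
c(s-1)^4&\le\frac12\int_1^s\!\!\int_1^s\big(\fp'(r)-\fp'(r')\big)\Big(\frac1{r'}-\frac1r\Big)dr\,dr'\\
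&=\big(\fp(s)-\fp(1)\big)\ln s-(s-1)\big(\fe(s)-\fe(1)\big)\le C(s-1)\epsilon_1.
\end{align*}
So $c\theta^{3N}\le\theta^{3N+1}$, which is false for small $\theta$.

\smallskip

Every limit state is thus $(\mu,0)$, and \eqref{far} holds. In particular $J(-\infty)=0$, and \eqref{flux} gives $\phi_*=0$. Hence $U=\sqrt{u^2-2\phi}$ and $V_d=V$. The estimates \eqref{est1} and \eqref{est2} now follow from Step 1, because $F\le1$ for $v_3<0$ and $\epsilon\le\theta^{3N+1}$. \hfill$\Box$

\section{Proof of Theorem \ref{thm2}}\label{Nec}

Here $c,C$ depend only on $\phi_b,u_0$. For a sheath $\phi''$ is bounded, so $\phi'\to0$ at $-\infty$. By Lemma \ref{lemF} and \eqref{far},
\[
m=u,\qquad \CE=\CE_\mu,\qquad P=P_\mu,\qquad H\le H_\mu.
\]

\noindent{\it Step 1. Proof of (1).} The function $\fp$ of \eqref{pe} satisfies $\fp'(1)=\delta\le2$ and $\fp''\le C$ on $[\frac12,1]$. Let $s=1-c_1\delta$, with $c_1>0$ so small that $s\ge\frac12$, $\ln s>\phi_b$, and $\fp'\ge\delta/2$ on $[s,1]$. There is a point $x$ with $\phi(x)=\ln s$.

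Put $\vartheta=\theta s^{2/3}$ and $M=M_{s,u/s,\vartheta}$. Then $\int v_3M=u$ and $\ln M=-c_\theta-|v-(u/s)e_3|^2/2\vartheta$. At the point $x$ we have $\int v_3^2F\ge P_\mu-s$, and so
\begin{align*}
\frac\vartheta u\int v_3h(F|M)&=\frac\vartheta u(H+c_\theta u)+\frac{\CE_\mu}u-\ln s-\frac1s\int v_3^2F+\frac{u^2}{2s^2}\\
&\le\frac{\fp(s)-\fp(1)}s-\big(\fe(s)-\fe(1)\big)\\
&=-\int_s^1\fp'(r)\Big(\frac1s-\frac1r\Big)dr\le-c\delta^3.
\end{align*}
Only $v_3<0$ contributes negatively to the left side. Moreover $h(F|M)\le F\ln^+F+F|\ln M|+M$ and $\vartheta|\ln M|\le C\jb{v}^2$. Hence $c\delta^3\le C\CB(x)+e^{-c/\theta}$, which proves (1).

\smallskip
\noindent{\it Step 2. Proof of (2).} We may assume that $u<1$. A monotone potential is nonincreasing, so $U=\sqrt{u^2-2\phi}\ge u$ is nondecreasing. By \eqref{Theta}, $\Theta$ is nonincreasing, and $\Theta(0)\ge0$ by \eqref{BC}. Therefore
\[
0\le\Theta=U\big(2V(\phi)-\phi'^2\big)+(5u-2U)\theta.
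\]
It follows that $V\ge-\frac32\theta$ on $[\phi_b,0]$. Now $V(0)=V'(0)=0$, $V''(0)=1-u^{-2}$, and $|V'''|\le C$ on this interval. Evaluating $V$ at $-c_1(1-u^2)$, with $c_1$ small, gives $(1-u^2)^3\le C\theta$. This proves (2). \hfill$\Box$

\end{document}
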